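\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\pa}{\partial}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}

\title[Dispersion for the soft FPU system]{Dispersion in the energy space for the soft Fermi--Pasta--Ulam system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

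\begin{abstract}
We study the infinite Fermi--Pasta--Ulam (FPU) system with an even potential whose quartic coefficient is negative. Examples are the soft $\beta$-chain and the chain of coupled rotors. We prove that every solution which is small in the energy space obeys global space-time bounds and tends to zero uniformly in space. No localization in space or in frequency is assumed. This confirms, for the FPU system, the conjecture of Ifrim and Tataru on defocusing cubic flows. The sign condition cannot be dropped.
\end{abstract}

\maketitle

\section{Introduction}

The Fermi--Pasta--Ulam (FPU) system is a chain of unit masses in which neighbors are joined by nonlinear springs. Since the computations in \cite{FPU} and their interpretation by Zabusky and Kruskal \cite{ZK}, much of the rigorous work on the infinite chain has concerned coherent motion. Solitary waves were constructed by Friesecke and Wattis \cite{FW} and by Friesecke and Pego \cite{FP}. Long waves were shown to follow the Korteweg--de Vries (KdV) equation by Schneider and Wayne \cite{SW}. Hong, Kwak and Yang \cite{HKY} then approached the chain as a dispersive equation, and their method was carried to rough data and to longer times by Koch and Liu \cite{KL} and by Hong and Jang \cite{HJ}.

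Less is known about the opposite behavior, in which the energy spreads out for all time. Mielke and Patz \cite{MP} proved that small localized solutions decay like linear waves when the nonlinear force has degree greater than four. That result does not reach the $\beta$-chain, whose force is cubic, or data that merely have finite energy.

For equations on the line, Ifrim and Tataru \cite{IT1} conjectured that one-dimensional dispersive flows with a defocusing cubic nonlinearity and small data have global dispersive solutions. Here the data need not be localized, and dispersion means global Strichartz and bilinear $L^2$ bounds. The conjecture has been proved for Schr\"odinger-type equations \cite{IT1,IMT} and for more general dispersion relations \cite{IT4}. Those models are invariant under phase rotation, their dispersion relations have nonvanishing curvature, and their four-wave resonances are trivial. The FPU system has none of these properties, and we know of no decay theorem in the energy space for a chain with a cubic force.

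In this article we prove such a theorem. In terms of the relative displacements $r_n$ and the momenta $p_n$, the system reads
\begin{equation}\label{FPU}
\boxed{\quad \pa_t r_n=p_{n+1}-p_n,\qquad \pa_t p_n=V'(r_n)-V'(r_{n-1}),\qquad n\in\Z.\quad}
\end{equation}
It conserves the energy $\sum_n\{\frac12p_n^2+V(r_n)\}$. We assume that
\begin{equation}\label{V}
V\in C^\infty\ \text{is even},\qquad V(0)=0,\qquad V''(0)>0,\qquad V^{(4)}(0)<0.
\end{equation}
This covers the $\beta$-potential $\frac12r^2+\frac\beta4r^4$ with $\beta<0$ and the rotor potential $1-\cos r$.

\begin{theorem}[Dispersion in the energy space]\label{main}
If $V$ satisfies \eqref{V}, then there exists $\varepsilon_0>0$ with the following property. Suppose that
$$\varepsilon:=\|r(0)\|_{\ell^2}+\|p(0)\|_{\ell^2}\le\varepsilon_0.$$
Then the solution to \eqref{FPU} is global, and the following hold.\\
$(i)$ (Space-time bound)
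$$\int_\R\sum_{n\in\Z}\Big\{r_n^8+p_n^8+(r_{n+1}-r_n)^6+(p_{n+1}-p_n)^6\Big\}\,dt\ls\varepsilon^4.$$
$(ii)$ (Uniform decay)
$$\lim_{t\to\pm\infty}\big(\|r(t)\|_{\ell^\infty}+\|p(t)\|_{\ell^\infty}\big)=0.$$
\end{theorem}

A global bilinear $L^2$ bound holds as well; see \eqref{final}. The theorem rules out small solitary waves, small breathers, and every other small solution that keeps returning to a concentrated state, whatever path it follows.

The sign in \eqref{V} is needed. For $\beta>0$ the $\beta$-chain has solitary waves of arbitrarily small energy \cite{FW}. Thus, \emph{for $\beta\ne0$, all small finite-energy solutions of the $\beta$-chain decay if and only if $\beta<0$}. Small solitary waves also exist whenever $V'''(0)\neq0$ \cite{FP}. No uniform rate is possible in $(ii)$, because the hypothesis is essentially invariant under time translation.

As in \cite{HKY}, we treat the chain as a dispersive equation. The group velocity of the FPU flow is monotone on the whole frequency range, and it degenerates only at the two sound speeds, where it behaves like that of the Airy flow. The chain therefore has the bilinear smoothing of KdV, which general lattice equations lack, and its counter-propagating waves interact transversally. In \cite{HKY} this is used perturbatively, on the KdV time scale. We use it to build monotone quantities, which give information for all time. There are two obstacles.

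First, the chain has nontrivial (umklapp) four-wave resonances \cite{LS}, so no normal form removes the quartic terms from its approximate conservation laws. We show that what remains is a product of two null forms (Lemma \ref{div4}), and we prove a global bilinear estimate for these null forms.

Second, the energy is subcritical at long wavelengths. At frequencies below $\varepsilon^2$, a solution of size $\varepsilon$ behaves like a \emph{large} solution of the modified KdV equation, and off-diagonal interactions are no longer small as they are in \cite{IT1}. We prove a lattice counterpart of Tao's monotonicity inequality for defocusing KdV equations \cite{Tao} (Proposition \ref{pressure}). We then insert it into an interaction functional whose length scale is chosen, at each point and time, by the local energy of the solution. This functional is the main new tool.

Interaction Morawetz estimates go back to \cite{CKSTT}, and in one dimension to \cite{CGT,PV}. The use of multilinear corrections to densities and fluxes in such estimates is taken from \cite{IT1}. Localized interaction functionals with a time-dependent scale were used by Dodson \cite{D1,D2}, who combined them with Tao's inequality in \cite{D2}.

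We do not describe the asymptotic shape of the solution, and we do not treat potentials with $V'''(0)=0$ that contain odd terms of higher order.

\subsection{Organization of the paper}
In Section \ref{sec:outline} we reformulate the system and reduce Theorem \ref{main} to two propositions. Section \ref{sec:pre} collects facts on multilinear forms and local averages. Approximate conservation laws are constructed in Section \ref{sec:laws}. The bilinear estimate is proved in Section \ref{sec:bilinear}, the positivity of the pressure in Section \ref{sec:pressure}, and the Morawetz estimate in Section \ref{sec:morawetz}.

\subsection{Notations and basic definitions}
Implicit constants depend only on $V$ unless stated otherwise. We write $\langle z\rangle=(1+z^2)^{1/2}$, $\T=\R/2\pi\Z$, and $\phi_R(z)=R^{-1}\phi(z/R)$. For a sequence $u$ we set $u_m=\int_\T\hat u(\theta)e^{im\theta}d\theta$ and
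$$(Au)_m=\tfrac12(u_{m+1}+u_{m-1}),\qquad (Du)_m=\tfrac12(u_{m+1}-u_{m-1}).$$
These operators have the symbols $\cos\theta$ and $i\sin\theta$, and $A^2-D^2=1$. For a function $\phi$ on $\R$ we put $\phi*u(x)=\sum_m\phi(x-m)u_m$.

\section{Outline of the proof}\label{sec:outline}

\subsection{Reformulation of FPU as a first-order equation}
By rescaling time and amplitude, we may assume that $V''(0)=1$ and $V^{(4)}(0)=-4$. We interlace the two unknowns, as is customary for the Toda lattice (see, e.g., \cite{KL}):
$$v_{2n}(t)=V'\big(r_n(\tfrac t2)\big),\qquad v_{2n-1}(t)=-p_n(\tfrac t2).$$
For small solutions, \eqref{FPU} becomes
\begin{equation}\label{eq}
\boxed{\quad \pa_tv_m=-F_m(v_m)(Dv)_m,\qquad F_m(v)=1-b_mv^2+\tfrac f2b_mv^4+O(v^6).\quad}
\end{equation}
Here $F_m=1$ for odd $m$, $F_m(V'(r))=V''(r)$ for even $m$, $b_m=1+(-1)^m$, and $f$ is a constant. The group velocity is $\cos\theta$. Long waves moving to the right sit near $\theta=0$, and those moving to the left sit near $\theta=\pi$. They are exchanged by the symmetry
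\begin{equation}\label{sym}
v_m(t)\mapsto(-1)^mv_m(-t).
\end{equation}

The energy density $e_m=\int_0^{v_m}2s\,F_m(s)^{-1}ds$ satisfies
\begin{equation}\label{energy}
\pa_te_m=v_{m-1}v_m-v_mv_{m+1},\qquad e_m=v_m^2+\tfrac12b_mv_m^4+\tfrac{4-f}6b_mv_m^6+O(v_m^8).
\end{equation}
Hence $M=\sum_me_m\sim\|v\|_{\ell^2}^2\sim\varepsilon^2$ is conserved. Since \eqref{eq} is an ordinary differential equation in $\ell^2$, small solutions are global, and $|v_m(t)|\ls M^{1/2}$. From now on $M>0$ is sufficiently small.

\subsection{Reduction to two estimates}
Define
$$a_m=(v_{m-1}^2+v_m^2+v_{m+1}^2)^{1/2},\qquad d_m=a_m^2(Dv)_m^2+a_m^6,\qquad Z=\sum_ma_m^2d_m,$$
and
$$\cN_{m,n}=v_m(Av)_n-(Av)_mv_n,\qquad B=\sum_{m,n}w(m-n)\,\cN_{m,n}^2.$$
The weight $w>0$ is even and rapidly decreasing. It depends only on $V$ and is fixed in Section \ref{sec:bilinear}. The symbol of the null form $\cN_{m,n}$ contains the difference of two group velocities. For long waves, $\cN_{m,m+1}$ is essentially the product of the right-moving and left-moving amplitudes.

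\begin{proposition}[Bilinear estimate]\label{bilinear}
For every $T>0$,
$$\int_0^TB\,dt\ls M^2+\int_0^TZ\,dt.$$
\end{proposition}

\begin{proposition}[Interaction Morawetz estimate]\label{morawetz}
For every $T>0$,
$$\int_0^TZ\,dt\ls M^2+M\int_0^T(B+Z)\,dt.$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
All integrals over $[0,T]$ are finite. For small $M$, the two propositions and \eqref{sym} give
\begin{equation}\label{final}
\int_\R(Z+B)\,dt\ls M^2.
\end{equation}
Since $|Dv|\le a$, we have $\sum_m\{v_m^8+(Dv)_m^6\}\ls Z$, which proves $(i)$. The function $t\mapsto\sum_mv_m^8$ is integrable and, by \eqref{eq}, Lipschitz. It therefore tends to zero, which proves $(ii)$.
\end{proof}

\begin{remark}
The idea behind Proposition \ref{morawetz} is as follows. Average the energy and the momentum over a window of length $R$. The averages obey equations of Euler type whose pressure is positive, up to localization errors. The errors are harmless if the mean energy density in the window is much larger than $R^{-2}$. The nonlinear term $Z$ is controlled if this density is not too much larger than $R^{-2}$. No single $R$ meets both requirements, so we let $R$ depend on the solution. Varying $R$ creates new errors. We make them small by measuring the density on a larger window, of length $LR$.
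\end{remark}

\section{Preliminaries}\label{sec:pre}

\subsection{Multilinear forms}
Let $n$ be even. Let $U_n$ be the set of $\theta\in\T^n$ such that $\theta_1+\dots+\theta_n-k\in\pi\Z$ for some $k=k(\theta)\in(-1,1)$. It is the union of the \emph{normal} part $U_n^0$, where this multiple of $\pi$ is even, and the \emph{umklapp} part $U_n^1$. Put
$$\Sigma_n=\{k=0\}=\Sigma_n^0\cup\Sigma_n^1,\qquad\Omega=\sin\theta_1+\dots+\sin\theta_n.$$
The points of $\{0,\pi\}^n$ are called \emph{low}. Among them, the origin and $(\pi,\dots,\pi)$ are called \emph{pure}.

A symbol $Q\in C_c^\infty(U_n)$ defines a \emph{form} of degree $n$, which we denote by the same letter:
$$Q(x)=\int_{\T^n}Q(\theta)e^{ikx}\hat v(\theta_1)\cdots\hat v(\theta_n)\,d\theta,\qquad x\in\R.$$
Symbols are symmetrized whenever they are evaluated. A form is \emph{even} if its symbol is real and even, and \emph{odd} if its symbol is imaginary and odd. Subscripts indicate the degree. We use the following rules.

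\begin{itemize}
\item The operator $\pa_x$ multiplies the symbol by $ik$. The integral $\int Q\,dx$ depends only on $Q|_{\Sigma_n}$. Every smooth function on $\Sigma_n$ extends to a symbol, and a symbol that vanishes on $\Sigma_n$ is $k$ times a symbol.
\item A factor $\cos\theta_i$ or $i\sin\theta_i$ replaces one copy of $v$ by $Av$ or $Dv$. A factor $\cos\theta_j-\cos\theta_i$ replaces two copies by a null form $\cN$.
\item Along \eqref{eq}, $\pa_tQ$ is the form $-i\Omega Q$ plus terms of higher degree. The term of degree $n+2$ has the symbol
\begin{equation}\label{subst}
n\sum_{\tau\in\{0,\pi\}}Q(\theta_1+\theta_2+\theta_3+\tau,\theta_4,\dots,\theta_{n+2})\,i\sin\theta_3.
\end{equation}
Time derivatives of even forms are odd.
\end{itemize}

The kernel of a form decays rapidly in all the differences $x-m_i$. Hence a form with arguments $u^1,\dots,u^n$ satisfies
\begin{equation}\label{star}
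|Q(x)|\ls\sum_{\ell\ge1}\ell^{-100}\,u^{1*}\cdots u^{n*},\qquad u^*:=\max_{|m-x|\le\ell}|u_m|.
\end{equation}
We abbreviate \eqref{star} as $Q\prec u^{1*}\cdots u^{n*}$. In particular, terms of degree at least eight, including Taylor remainders, are $O(Z)$ in $L^1$. If $|Dv|$ attains its maximum over the window at the site $m$, then telescoping gives $v^*\ls\ell a_m$. Thus
\begin{equation}\label{tele}
(v^*)^j(Dv)^*\ls\ell^j\,(a^j|Dv|)^*.
\end{equation}

\subsection{Division of symbols}
By a partition of unity, a smooth function belongs to the ideal generated by finitely many smooth functions as soon as it does so near each point. We say that a function \emph{vanishes to second order} at a point if it vanishes there together with its first derivatives.

\begin{lemma}[Sextic forms]\label{div6}
Let $Q$ be smooth on $\Sigma_6$.\\
$(i)$ If $Q$ vanishes to second order at all low points, then it extends to a form with $\|Q\|_{L^1}\ls Z$.\\
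$(ii)$ If $Q$ vanishes to second order at the two pure points, then it extends to a form with the same property. There is a rapidly decreasing $w_Q$ such that, whenever $w\ge w_Q$, this form satisfies $\|Q\|_{L^1}\le\delta B+C_\delta Z$ for every $\delta>0$.
\end{lemma}

\begin{proof}
At a point of $\Sigma_6$ that is not low, at least two of the $\sin\theta_i$ are nonzero. Near a low point, let $\xi_i$ be the displacement of $\theta_i$. Then $\sin\theta_i/\xi_i\neq0$ and $\xi_i^2=-\sum_{j\ne i}\xi_i\xi_j$. So in case $(i)$, $Q$ lies in the ideal generated by $\sin\theta_i\sin\theta_j$ with $i\ne j$. We extend the coefficients and apply \eqref{star} and \eqref{tele}.

At a low point that is not pure, some difference $\cos\theta_i-\cos\theta_j$ is nonzero. In case $(ii)$ we add these differences to the generators. They produce rapidly convergent sums of terms $\cN_{m_1,m_2}v_{m_3}\cdots v_{m_6}$, to which we apply Young's inequality.
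\end{proof}

The \emph{trivial resonances} are the permutations of $(\theta,-\theta,\theta',-\theta')\in\Sigma_4^0$.

\begin{lemma}[Quartic forms]\label{div4}
$(i)$ A smooth function on $\Sigma_4^0$ that vanishes on the trivial resonances is a smooth multiple of $\Omega$.\\
$(ii)$ A smooth, symmetric, odd function on $\Sigma_4^1$ lies in the ideal generated by $\Omega$ and the three products
\begin{equation}\label{products}
(\cos\theta_{i_1}-\cos\theta_{i_2})(\cos\theta_{i_3}-\cos\theta_{i_4}),\qquad\{i_1,i_2,i_3,i_4\}=\{1,2,3,4\}.
\end{equation}
\end{lemma}

\begin{proof}
$(i)$ On $\Sigma_4^0$ we have $\Omega=4\sin\frac{\theta_1+\theta_2}2\sin\frac{\theta_1+\theta_3}2\sin\frac{\theta_2+\theta_3}2$, and the three sums are local coordinates.

$(ii)$ The products \eqref{products} all vanish only if three of the cosines coincide. Up to permutation, the point is then $(\theta,\theta,-\theta,\pi-\theta)$ or $(\theta,\theta,\theta,\pi-3\theta)$. There $\Omega$ equals $2\sin\theta$ or $2\sin\theta\,(3-2\sin^2\theta)$, respectively. So the generators have common zeros only at low points, and by symmetry it suffices to work near $(0,0,0,\pi)$.

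In the coordinates $\theta_1,\theta_2,\theta_3$ we have $\Omega=2(\theta_1+\theta_2+\theta_3)+O(|\theta|^3)$. The surface $\{\Omega=0\}$ is therefore a smooth graph over the plane $\theta_1+\theta_2+\theta_3=0$. It is invariant under permutations and under negation. On this surface our function has no terms of degree zero or two, because it is odd. It has no linear term, because it is symmetric. So it lies in $\mathfrak m^3$, where $\mathfrak m$ is the maximal ideal of germs on the surface.

Since $\cos\theta_i-\cos\theta_4\ne0$ for $i\le3$, our ideal contains $\cos\theta_1-\cos\theta_2$ and $\cos\theta_1-\cos\theta_3$. Their leading parts are multiples of $\theta_3(\theta_1-\theta_2)$ and $\theta_2(\theta_1-\theta_3)$. These two binary quadratic forms are coprime, so their products with linear forms span the four-dimensional space of cubics. By Nakayama's lemma, the ideal contains $\mathfrak m^3$.
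\end{proof}

\subsection{Local averages}
We use two windows,
$$\chi(z)=\langle z\rangle^{-5},\qquad\omega(z)=\langle z\rangle^{-4}.$$
Let $\zeta\in\{\chi,\omega\}$, $z\in\R$ and $R\ge1/M$, and write $[u]=[u]_\zeta=\zeta_R*u(z)$. We have $\zeta_R(z-x)\ls\langle x-m\rangle^5\zeta_R(z-m)$, so the sums and maxima in \eqref{star} disappear after averaging. For $|c|\le2$, set
\begin{gather*}
g=g_c=(A-c)v,\qquad\mu=[v^2],\qquad c_\zeta=[vAv]/\mu,\\
\cR(c)=\big(R^{-2}|1-c^2|+R^{-4}\big)\mu,\qquad\cD(c)=[g_c^2+d]+\cR(c).
\end{gather*}
We attach the subscript $\zeta$ to these quantities when needed. The mean velocity $c_\zeta$ satisfies $|c_\zeta|\le1+C/R$ and
\begin{equation}\label{variance}
[g_c^2]=[g_{c_\zeta}^2]+\mu(c-c_\zeta)^2.
\end{equation}
By \eqref{variance} and Young's inequality, for every $\delta>0$,
\begin{equation}\label{Rc}
\cR(c)\le\delta[g_c^2]+C_\delta\cR(c_\zeta).
\end{equation}
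Finally, put $\Gamma_{m,n}=\cN_{m,n}^2+v_m^2d_n+v_n^2d_m\ge0$. Expanding the square gives
\begin{equation}\label{E}
\cE_\zeta(R,z):=\sum_{m,n}\zeta_R(z-m)\zeta_R(z-n)\Gamma_{m,n}=2\mu\,[g_{c_\zeta}^2+d].
\end{equation}

\begin{lemma}\label{nondeg}
For $|c|\le2$, we have
$$\mu^2\ls[v^4],\qquad\mu^3\ls[d],\qquad|1-c^2|\,[v^4]\ls[g_c^2+d]+R^{-4}\mu,\qquad R^{-2}[(Dv)^2]\ls\cD(c).$$
\end{lemma}

\begin{proof}
The first two bounds are Jensen's inequality. For the other two, we use
$$(1-c^2)v=(A+c)g-D^2v.$$
Multiplying by $\zeta_Rv^3$ and summing by parts, we get
$$|1-c^2|[v^4]\ls[g^2+d]+R^{-1}[a^3|Dv|].$$
Here $R^{-1}a^3|Dv|\ls d+R^{-2}a^4\ls d+R^{-4}a^2$. Multiplying instead by $\zeta_Rv$, we get
$$[(Dv)^2]\ls|1-c^2|\mu+(\mu[g^2])^{1/2}+R^{-2}\mu.\qedhere$$
\end{proof}

\begin{lemma}[Gagliardo--Nirenberg inequality]\label{GN}
For $|c|\le2$, we have
$$\frac1R\sum_{|m-z|\le R}a_m^2d_m\ls(R\mu_\omega)^2\,\cD_\omega(c).$$
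\end{lemma}

\begin{proof}
We first show that every finitely supported $v\neq0$ satisfies
\begin{equation}\label{GNglobal}
Z\ls\|v\|_{\ell^2}^4\Big\{\|g_c\|_{\ell^2}^2+\sum_ma_m^2(Dv)_m^2\Big\}.
\end{equation}
We may take the minimizing value $c=\langle v,Av\rangle/\|v\|_{\ell^2}^2\in(-1,1)$. Then
$$\|Dv\|_{\ell^2}^2=\|v\|_{\ell^2}^2-\|Av\|_{\ell^2}^2\le(1-c^2)\|v\|_{\ell^2}^2.$$
The sequence
\begin{equation}\label{W}
W_m=v_m^2-2cv_mv_{m+1}+v_{m+1}^2=(v_{m+1}-cv_m)^2+(1-c^2)v_m^2
\end{equation}
satisfies $W_m-W_{m-1}=4(Dv)_mg_m$. Hence $\|W\|_{\ell^\infty}^2\le16(1-c^2)\|v\|_{\ell^2}^2\|g\|_{\ell^2}^2$. Also $(1-c^2)v_m^2\le W_m$ and $(Dv)_m^2\le\|W\|_{\ell^\infty}$. Therefore
$$\sum_ma_m^4(Dv)_m^2\ls\frac{\|W\|_{\ell^\infty}^2}{1-c^2}\|v\|_{\ell^2}^2\ls\|v\|_{\ell^2}^4\|g\|_{\ell^2}^2.$$
Next, $|v_{m+1}^3-v_{m-1}^3|\ls a_m^2|(Dv)_m|$ gives $\|v\|_{\ell^\infty}^6\ls\|v\|_{\ell^2}^2\sum_m a_m^2(Dv)_m^2$. This bounds $\sum_m a_m^8$ and proves \eqref{GNglobal}.

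Now apply \eqref{GNglobal} to $\phi v$. Here $\phi$ is a smooth cut-off at scale $R$, equal to one for $|m-z|\le2R$ and to zero for $|m-z|\geq3R$. We have $\|\phi v\|_{\ell^2}^2\ls R\mu_\omega$ and
$$(A-c)(\phi v)=\phi g+(A\phi-\phi)Av+D\phi\,Dv,\qquad D(\phi v)=A\phi\,Dv+D\phi\,Av.$$
By Lemma \ref{nondeg} and $R^{-2}a^4\le a^6+R^{-4}a^2$, the expression in braces is $O(R\,\cD_\omega(c))$.
\end{proof}

\section{Approximate conservation laws}\label{sec:laws}

Fix an even Schwartz function $\psi\ge0$ with $\int\psi=1$ whose Fourier transform $\hat\psi(k)=\int\psi e^{-ikx}dx$ is supported in $(-1,1)$. Let $\psi_1=\psi*\mathbf 1_{[-1/2,1/2]}$, and set
$$\rho=\psi*e\geq0,\qquad j(x)=\sum_m\psi_1(x-m-\tfrac12)v_mv_{m+1}.$$
By \eqref{energy},
\begin{equation}\label{mass}
\pa_t\rho+\pa_xj=0,\qquad\int\rho\,dx=M.
\end{equation}
On $U_2^0$ put
$$y=\cos(\theta_1-\tfrac k2),\qquad\sigma=\frac{\sin(k/2)}{k/2}.$$
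Then $\rho_2=\hat\psi$, $j=\hat\psi\sigma y$ and $\Omega=k\sigma y$. All quadratic symbols below vanish on $U_2^1$.

We need two further laws, associated with the polynomials
$$\varphi(y)=y\qquad\text{and}\qquad\varphi(y)=y-\tfrac13y^3.$$
The first is the law for the momentum. A point of $\Sigma_4$ is called \emph{special} if all the $\cos\theta_i$ have a common value in $(-1,1)$ and the point is not a trivial resonance. Up to permutation, such a point is $(\theta,\theta,\theta,\theta)$ with $4\theta\in\pi\Z$, or $(\theta,\theta,\theta,-\theta)$ with $2\theta\in\pi\Z$, where $\sin\theta\ne0$. So there are finitely many special points, and $\Omega\neq0$ at each of them.

\begin{proposition}[Approximate conservation laws]\label{laws}
For each of the two polynomials $\varphi$, there are even forms $P=P_2+P_4$ and $\Pi=\Pi_2+\Pi_4+\Pi_6$, with $P_2=\hat\psi\varphi(y)$ and $\Pi_2=\hat\psi\sigma y\varphi(y)$, such that the following hold.\\
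$(i)$ The source $S=\pa_tP+\pa_x\Pi$ satisfies $\|S\|_{L^1}\ls B+Z$, provided that $w$ dominates a fixed rapidly decreasing function. Moreover, $S_2=0$, the symbol $S_4$ vanishes to second order at all low points, and $S_6$ vanishes to second order at the pure points.\\
$(ii)$ For $\varphi(y)=y$, there is a real odd symbol $\nu$, supported near the special points, such that on $U_4^0$
$$P_4=k\nu,\qquad\Pi_4=-\tfrac12\psi_1*(v_{m-1}v_m^2v_{m+1})+\Omega\nu.$$
Furthermore, $\Pi_4-cP_4+c^2\rho_4$ vanishes at each special point when $c=\cos\theta_1$.
\end{proposition}

\begin{proof}
The identity $\Omega=k\sigma y$ gives $S_2=0$. Let $Q$ be the quartic part of $\pa_tP_2$. Since $\int P_2\,dx=\langle v,\varphi(A)v\rangle$, the restriction of $Q$ to $\Sigma_4$ is a constant multiple of $\sum_{i\ne j}\varphi(\cos\theta_i)\sin\theta_j$. This function is odd and symmetric, and it vanishes on the trivial resonances. By Lemma \ref{div4},
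$$Q=i\Omega P_4+S_4\qquad\text{on }\Sigma_4,$$
where $S_4$ is supported in $\Sigma_4^1$ and lies in the ideal generated by \eqref{products}. We extend $P_4$ and the coefficients of $S_4$ to symbols. After symmetrizing, we may assume that $P_4$ is even and $S_4$ is odd. Define the even form $\Pi_4$ by
$$Q-i\Omega P_4-S_4=-ik\Pi_4.$$
The form $S_4$ is a rapidly convergent sum of products $\cN_{m_1,m_2}\cN_{m_3,m_4}$, so $\|S_4\|_{L^1}\ls B$ for a large enough weight. Each product \eqref{products} vanishes to second order at the low points of $U_4^1$.

Suppose that $\varphi(y)=y$. Then $P_2=\sum_m\psi(x-m-\frac12)v_mv_{m+1}$. With $T_m=\frac12(v_m^2+F_m(v_m)v_{m-1}v_{m+1})$, equation \eqref{eq} gives
$$\pa_t(v_mv_{m+1})=T_m-T_{m+1}+(-1)^mv_m^2v_{m+1}^2+O(v_m^6+v_{m+1}^6).$$
So on $U_4^0$ we may take $P_4=0$ and $\Pi_4=-\frac12\psi_1*(v_{m-1}v_m^2v_{m+1})$. Replacing $(P_4,\Pi_4)$ by $(P_4+k\nu,\Pi_4+\Omega\nu)$ does not change $S_4$. On $\Sigma_4$ it adds $\Omega\nu$ to $\Pi_4-cP_4+c^2\rho_4$. The values to be cancelled at the special points are even and symmetric, and $\Omega$ is odd and nonzero there. Hence a symmetric odd $\nu$ as in $(ii)$ exists.

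Finally, let $Q'$ be the sextic part of $\pa_t(P_2+P_4)$. It is odd, so it vanishes at the pure points. Its differential there is symmetric, and hence a multiple of $dk$. Thus Lemma \ref{div6} $(ii)$ applies to $Q'|_{\Sigma_6}$. Let $S_6$ be the resulting extension, made odd, and define $\Pi_6$ by $Q'-S_6=-ik\Pi_6$. The remaining terms of $S$ have degree at least eight.
\end{proof}

We also need a few values of these symbols. The values of a symbol at the low points are encoded by the polynomial in $X,Y$ obtained by evaluating the form at $v_m=X+(-1)^mY$.

\begin{lemma}[Values at low points]\label{values}
$(i)$ For both polynomials $\varphi$, the sextic part of $\int(\rho\Pi-jP)\,dx$ vanishes at the pure points.\\
$(ii)$ For $\varphi(y)=y$, the coefficients of $X^3Y$ in $P_4,\Pi_4,\rho_4$ are $\frac43,\frac23,2$. The coefficients of $X^6$ in $\Pi_6,\rho_6$ are $\frac16(f-\frac43)$ and $\frac16(4-f)$.
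\end{lemma}

\begin{proof}
Comparing the linear Taylor terms of symbols at low points amounts to letting $X,Y$ vary slowly and keeping the terms with one derivative. At this order, \eqref{eq} reads
$$X_t=-X_x+\Xi,\qquad Y_t=Y_x+\Xi,\qquad\Xi=\Big\{(X+Y)^2-\tfrac f2(X+Y)^4\Big\}(X_x-Y_x)+\cdots.$$
By Proposition \ref{laws} $(i)$, neither the quartic terms of $S$ nor its term $X^5X_x$ appear.

$(i)$ Take $Y=0$, and write $P=\varphi(1)X^2+\alpha_0X^4$ and $\Pi=\varphi(1)X^2+\alpha_1X^4+\cdots$. The coefficient of $X^3X_x$ gives $\alpha_1-\alpha_0=-\frac12\varphi(1)$. Since $\rho=X^2+\frac12X^4+\cdots$ and $j=X^2$, the coefficient of $X^6$ in $\rho\Pi-jP$ is
$$\alpha_1+\tfrac12\varphi(1)-\alpha_0=0.$$
The other pure point is treated in the same way, by \eqref{sym}.

$(ii)$ The values for $\rho$ follow from \eqref{energy}. We have $P_2=X^2-Y^2$. Let $\alpha$ and $\alpha'$ be the coefficients of $X^3Y$ in $P_4$ and $\Pi_4$. The coefficients of $X^2YX_x$ and $X^3Y_x$ in $\pa_tP+\pa_x\Pi$ give
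$$2-3\alpha+3\alpha'=0,\qquad-2+\alpha+\alpha'=0.$$
Hence $\alpha=\frac43$ and $\alpha'=\frac23$. The form $P_4$ has no $X^4$ term. So the coefficient of $X^5X_x$ in $\pa_tP$ is $\alpha-f$, which gives the value for $\Pi_6$.
\end{proof}

\section{Bilinear estimate: Proof of Proposition \ref{bilinear}}\label{sec:bilinear}

In this section $P,\Pi,S$ correspond to $\varphi(y)=y-\frac13y^3$. Let
$$G(x)=\int_{-\infty}^x\rho\in[0,M],\qquad I_1=\int GP\,dx=O(M^2).$$
By \eqref{mass},
\begin{equation}\label{I1}
\frac{dI_1}{dt}=\int(\rho\Pi-jP)\,dx+\int GS\,dx=Q_4+Q_6+O\big(Z+M\|S\|_{L^1}\big),
\end{equation}
where $Q_4$ and $Q_6$ are the quartic and sextic parts of the first integral. The symbol of $Q_6$ is even and vanishes at the pure points, by Lemma \ref{values}. It therefore vanishes there to second order, and Lemma \ref{div6} $(ii)$ applies.

We now fix $w$ so that it dominates $w_{Q_6}$ and the weights required for both laws in Proposition \ref{laws}. Then, for every $\delta>0$,
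\begin{equation}\label{Q6}
|Q_6|\le\delta B+C_\delta Z,\qquad\|S\|_{L^1}\ls B+Z.
\end{equation}

The symbol of $Q_4$ is even and supported in $\Sigma_4^0$. We evaluate it at $(\theta,-\theta,\theta',-\theta')$, and write $y=\cos\theta$ and $y'=\cos\theta'$. There are six ways to assign two of the frequencies to $\rho_2$ or $j$. In four of them both factors see the same velocity, and the contribution is zero. The other two give
\begin{equation}\label{Q4}
\tfrac16(y-y')\big(\varphi(y)-\varphi(y')\big)=\tfrac1{18}(y-y')^2\big\{(1-yy')+(2-y^2-y'^2)\big\}.
\end{equation}

We compare $Q_4$ with sums of squares. For a smooth antisymmetric $h$ on $\T^2$, let
$$\cV[h]=\sum_m\Big|\iint(\cos\theta_1-\cos\theta_2)h(\theta_1,\theta_2)e^{im(\theta_1+\theta_2)}\hat v(\theta_1)\hat v(\theta_2)\,d\theta_1d\theta_2\Big|^2\ge0.$$
At the same trivial resonance, the symbol of $\cV[h]$ equals
\begin{equation}\label{Vh}
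\tfrac16(y-y')^2\sum_{\pm,\pm}|h(\pm\theta,\pm\theta')|^2.
\end{equation}
For $h_1=e^{i\theta_1}-e^{i\theta_2}$ the sum is $8(1-yy')$. For $h_2=\sin\theta_1-\sin\theta_2$ it is $4(2-y^2-y'^2)$. By \eqref{Q4}, the functionals $24Q_4$ and $\cV[h_1]+2\cV[h_2]$ agree on the trivial resonances.

Next, we have $B=\frac14\sum_lw(l)\cV[e^{il\theta_1}-e^{il\theta_2}]$. The function
$$\Phi(\tau)=\frac14\sum_lw(l)\frac{\sin^2(l\tau/2)}{\sin^2(\tau/2)}$$
is smooth, even and $2\pi$-periodic. Choose $C_1>\max\Phi$ and put $h_3=h_1\,(C_1-\Phi(\theta_1-\theta_2))^{1/2}$. By \eqref{Vh}, $B+\cV[h_3]$ agrees with $C_1\cV[h_1]$ on the trivial resonances. Hence the symbol of
$$\tilde Q=24C_1Q_4-B-\cV[h_3]-2C_1\cV[h_2]$$
vanishes there. This symbol is real and even on $\Sigma_4^0$. Indeed, this holds for each of the four terms, because on $\Sigma_4^0$
$$(e^{il\theta_1}-e^{il\theta_2})(e^{il\theta_3}-e^{il\theta_4})=2\cos l(\theta_1+\theta_3)-2\cos l(\theta_1+\theta_4).$$

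By Lemma \ref{div4} $(i)$, $i\tilde Q/\Omega$ is the symbol of a quartic functional $I_2=O(M^2)$. It is odd, so it vanishes at the low points. By \eqref{subst}, the sextic part of $dI_2/dt$ then vanishes to second order at all low points. Lemma \ref{div6} $(i)$ gives $dI_2/dt=\tilde Q+O(Z)$. Together with \eqref{I1} and \eqref{Q6}, this yields
$$B\le24C_1Q_4-\tilde Q\le\frac d{dt}(24C_1I_1-I_2)+(24C_1\delta+CM)B+C_\delta Z.$$
We take $\delta$ and $M$ small and integrate in time. This proves Proposition \ref{bilinear}.\qed

\section{Positivity of the pressure}\label{sec:pressure}

From now on $P,\Pi,S$ correspond to $\varphi(y)=y$. The \emph{pressure} in the frame of velocity $c$ is
$$\Lambda_c=\Pi-c(j+P)+c^2\rho.$$
Throughout this section $R\ge1/M$, and convolutions are evaluated at $z$.

\begin{lemma}\label{crude}
If $|\phi|+|\phi''|\ls\omega$ and $|c|\le2$, then
$$|\phi_R*(j-c\rho)|+|\phi_R*(P-c\rho)|\ls\big(\mu_\omega\cD_\omega(c)\big)^{1/2}.$$
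\end{lemma}

\begin{proof}
Both quadratic symbols equal $\frac12\hat\psi\,\{(\cos\theta_1-c)+(\cos\theta_2-c)\}$ plus $k^2$ times a symbol. They contribute $O((\mu[g^2])^{1/2}+R^{-2}\mu)$. The terms of higher degree contribute $O([v^4])$, and $[v^4]\le(\mu[d])^{1/2}$.
\end{proof}

\begin{proposition}[Positivity of the pressure]\label{pressure}
There are $\delta_0,c_0>0$ such that, for $|c|\le1+\delta_0$,
$$c_0[g_c^2+d]_\chi-C\cR_\chi(c)\le\chi_R*\Lambda_c\le C\cD_\chi(c).$$
\end{proposition}

\begin{proof}
We call a term \emph{negligible} if, for every $\delta>0$, its convolution with $\chi_R$ is bounded in absolute value by
$$(\delta+C_\delta M^{1/2})[g^2+d]+C_\delta\cR(c).$$
The remainder of degree eight in $\rho$ is negligible. We also note that $\chi_R*\psi\sim\chi_R$.

\emph{Step 1: the quadratic part.} The symbol of $\psi*g^2$ is $\hat\psi\{y^2-\sin^2\frac k2-2cy\cos\frac k2+c^2\}$. So the quadratic part of $\Lambda_c-\psi*g^2$ has the symbol
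$$\hat\psi\Big\{(\sigma-1)y(y-c)+\sin^2\tfrac k2-2cy(1-\cos\tfrac k2)\Big\}.$$
We have $1-cy=(1-c^2)-c(y-c)$ and $y=\frac12(\cos\theta_1+\cos\theta_2)+O(k^2)$. Hence this symbol is a combination of $k^2(1-c^2)$, $k^2(\cos\theta_i-c)$ and $k^4$. Its contribution is $O(\cR(c)+R^{-2}(\mu[g^2])^{1/2})$, which is negligible.

\emph{Step 2: the case $|c-1|\le\delta_0$.} By Proposition \ref{laws} $(ii)$, on $\Sigma_4^0$ and away from the special points, the quartic part of $\Lambda_c$ agrees with the convolution of $\psi$ and
\begin{equation}\label{hirota}
\tfrac12\big(c^2v_m^4-v_{m-1}v_m^2v_{m+1}\big)=\tfrac12v^2(Dv)^2-cv^3g-\tfrac12v^2g^2.
\end{equation}
By Lemma \ref{values}, the coefficient of $X^3Y$ in $\Lambda_c$ is $\frac23-\frac43c+2c^2$. In $\psi*((-1)^mv^3g)$ it is $2-4c$. Set
$$\kappa=\frac{\frac23-\frac43c+2c^2}{4c-2},\qquad\kappa'=\frac{f-\frac43+c^2(4-f)}6,$$
so that $\kappa=\frac23$ and $\kappa'=\frac49$ at $c=1$. We claim that $\Lambda_c-\psi*E$ is negligible, where
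$$E=g^2+\tfrac12v^2(Dv)^2-\tfrac12v^2g^2-\big(c+(-1)^m\kappa\big)v^3g+\kappa'v^6.$$

To see this, observe that
\begin{equation}\label{eith}
(1+c)(e^{i\theta}-1)=(1+e^{i\theta})\,i\sin\theta+(1-e^{i\theta})(\cos\theta-c).
\end{equation}
So a form of degree $n$ whose symbol vanishes at the origin is $\prec(v^*)^{n-1}((Dv)^*+g^*)$. For $n=6$, such a form is negligible by \eqref{tele} and $v^*\ls M^{1/2}$. This settles the sextic part of $\Lambda_c-\psi*E$, and it shows that $\psi*((-1)^mv^6)$ is negligible too.

Let $Q$ be the quartic part of $\Lambda_c-\psi*E$. It is even. Its restriction to $\Sigma_4$ vanishes near the origin and at the permutations of $(0,0,0,\pi)$. At every other point of $\Sigma_4$, at least two of the $\theta_i$ are nonzero. Hence, if $\delta_0$ is small,
$$Q=\sum_{i\ne j}(\cos\theta_i-c)(e^{i\theta_j}-1)Q_{ij}+kQ',$$
where the symbols $Q_{ij}$ vanish near the origin and all symbols are bounded uniformly in $c$. By \eqref{eith}, the sum is $\prec g^*(v^*)^2((Dv)^*+g^*)$, which is negligible. Near the origin, $Q'=Q/k$ is odd, so $Q'(0)=0$. The term $kQ'$ is a derivative in $x$, and we move the derivative onto $\chi_R$. Its contribution is then controlled by
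$$R^{-1}(v^*)^3\big((Dv)^*+g^*\big)\ls\delta(v^*)^2\big((Dv)^*+g^*\big)^2+\delta(v^*)^6+C_\delta R^{-4}(v^*)^2.$$
This is negligible, and the claim follows. It implies the upper bound.

For the lower bound, we use
$$\big(c+(-1)^m\kappa\big)v^3g\le\tfrac78g^2+\tfrac27\big(c^2+\kappa^2+2c\kappa(-1)^m\big)v^6.$$
At $c=1$ we have $\kappa'-\frac27(c^2+\kappa^2)=\frac2{63}>0$. So, for small $\delta_0$ and up to negligible terms,
$$\chi_R*\Lambda_c\gs[g^2+v^2(Dv)^2+v^6].$$
It remains to check that the right-hand side controls $[d]$. We have
$$v_{m\pm1}=cv_m+g_m\pm(Dv)_m,\qquad(Dv)_{m+1}=cv_{m+1}+g_{m+1}-v_m.$$
The first identity gives $a^2\ls v^2+g^2+(Dv)^2$. If $|(Dv)_m|\ge100(|v_m|+|g_m|+|g_{m+1}|)$, then both $|v_{m+1}|$ and $|(Dv)_{m+1}|$ are $\gs|(Dv)_m|$. In all cases, therefore,
$$(Dv)_m^4\ls v_m^2(Dv)_m^2+v_{m+1}^2(Dv)_{m+1}^2+M(g_m^2+g_{m+1}^2).$$
This completes Step 2 and fixes $\delta_0$. The symmetry \eqref{sym} takes $(P,\Pi)$ to another pair as in Proposition \ref{laws}, and takes $c$ to $-c$. So the case $|c+1|\le\delta_0$ follows as well.

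\emph{Step 3: the case $|c|\le1-\delta_0$.} Let $W$ be as in \eqref{W}, and let $Q$ be the quartic part of
$$\Lambda_c-\frac{\psi*W^2}{16(1-c^2)}.$$
We claim that $Q$ vanishes on the subset of $\Sigma_4\times(-1,1)$ where all the $\cos\theta_i$ equal $c$. This subset consists of the special points and of the curves of permutations of $(\theta,\theta,-\theta,-\theta)$.

At a special point, the first term vanishes by Proposition \ref{laws} $(ii)$. So does the second, because every pairing contains two equal frequencies and $1-2ce^{i\theta}+e^{2i\theta}=0$. On the curves, we compare the two symbols by averaging the densities over the phase of the wave $v_m=\cos(m\theta+\theta_0)$. For this wave $g=0$ and $W=\sin^2\theta$, and the mean of \eqref{hirota} is $\frac1{16}\sin^2\theta$. This proves the claim.

The differentials of the four functions $\cos\theta_i-c$ on $\Sigma_4\times(-1,1)$ have a common kernel only if $\sum_i1/\sin\theta_i=0$. Thus these functions are coordinates at the special points, and they cut out the curves with rank three. By Taylor's formula,
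$$Q=\sum_i(\cos\theta_i-c)Q_i+kQ',$$
with symbols bounded uniformly for $|c|\le1-\delta_0$. So $Q$ and the terms of higher degree contribute
$$O\big((M^{1/2}+R^{-1})[g^2+v^4]\big).$$
On the other hand, $W_m\sim v_m^2+v_{m+1}^2$ and $[d]\ls[v^4]$. With Step 1, this gives the lower bound. The upper bound follows from $[v^4]\ls\cD(c)$, which holds by Lemma \ref{nondeg}.
\end{proof}

\begin{remark}
The identity \eqref{hirota} belongs to the equation with $b_m\equiv1$, which is the defocusing version of Hirota's self-dual network \cite{Hi}. We do not use the integrability of that model. The sign in \eqref{V} enters through the sign of the term $\frac12v^2(Dv)^2$.
\end{remark}

\section{Interaction Morawetz estimate: Proof of Proposition \ref{morawetz}}\label{sec:morawetz}

\subsection{Choice of the length scale}
We use parameters $L,K\ge2$ and $\gamma\in(0,\frac15]$ with $L^{5\gamma}\le2$. They will be fixed independently of $M$. In this section, implicit constants do not depend on them unless this is indicated. For $R\ge R_0:=1/M$, define
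$$s(R,z)=\frac{R^2}K\,\omega_{LR}*\rho(z),\qquad H=(1-s^{-\gamma})_+,\qquad\eta=s^{-\gamma}\mathbf 1_{s>1}.$$
Since $0\le-z\omega'\le4\omega$ and $\omega\le1$, we have
\begin{equation}\label{s}
1\le R\pa_R\log s\le5,\qquad|\pa_z\log s|\ls\frac1{LR},\qquad s(R_0,z)<1.
\end{equation}
In particular, $H=0$ at $R=R_0$, and $\gamma\eta\le R\pa_RH\le5\gamma\eta$.

A bar marks a quantity computed with the window $\omega$ at the scale $LR$. Thus $\bar\mu\sim Ks/R^2$, the mean velocity at that scale is $\bar c$, and $\bar\cE=\cE_\omega(LR,z)$. Double integrals are taken over $z\in\R$ and $R\ge R_0$. The quantity that we shall control is
$$\cG=\iint\eta\,\cE_\chi(R,z)\,\frac{dz\,dR}R.$$
It is finite, because $\Gamma_{m,n}\ls a_m^2a_n^2$.

\begin{lemma}[Localization errors]\label{absorb}
Suppose that $s(R,z)>1$. For either window $\zeta$, and at either of the scales $R$ and $LR$, we have
$$\mu_\zeta\cR_\zeta(c_\zeta)\ls L^2K^{-1}\bar\cE.$$
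\end{lemma}

\begin{proof}
We have $R^{-2}\ls\bar\mu/K$ and $\mu_\zeta\ls L\bar\mu$. By \eqref{variance}, we also have $\mu_\zeta(c_\zeta-\bar c)^2\ls L\overline{[g_{\bar c}^2]}$. Hence
$$\mu_\zeta\cR_\zeta(c_\zeta)\ls\frac{L^2}K\bar\mu\Big\{|1-\bar c^2|\bar\mu^2+\bar\mu^{3/2}\overline{[g_{\bar c}^2]}^{\,1/2}+\bar\mu^3\Big\}.$$
By Lemma \ref{nondeg} and $R^{-4}\bar\mu\ls\bar\mu^3$, the expression in braces is $\ls\overline{[g_{\bar c}^2+d]}$. We conclude by \eqref{E}.
\end{proof}

Define the mixed-scale interaction
$$\cE(R_1,R_2;z)=\sum_{m,n}\omega_{R_1}(z-m)\,\omega_{R_2}(z-n)\,\Gamma_{m,n}.$$

\begin{lemma}[Comparison of scales]\label{compare}
For $\lambda_1,\lambda_2\in\{1,L\}$, we have
$$\iint\eta\,\cE(\lambda_1R,\lambda_2R;z)\,\frac{dz\,dR}R\ls\cG.$$
\end{lemma}

\begin{proof}
By \eqref{s}, there is $C_0\ge4$ with the following property. If $R'=\lambda R$ with $\lambda\ge C_0$, and $|z-z'|\le R'$, then $s(R,z)\le s(R',z')\ls\lambda^5s(R,z)$. Consequently,
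\begin{equation}\label{eta}
\eta(R,z)\ls\lambda^{5\gamma}\eta(R',z').
\end{equation}
Let $u=\mathbf 1_{[-1,1]}$, so that $\omega_R\ls\sum_{l\ge0}2^{-3l}u_{2^lR}$. Fix $l_1,l_2\ge0$, and put $R_i=2^{l_i}\lambda_iR$ and $R'=C_0\max(R_1,R_2)$. The integral of $u_{R_1}(z-m)u_{R_2}(z-n)$ in $z$ is $O(1/R')$, and it vanishes unless $|m-n|\le R'/2$. We apply \eqref{eta} for all $z'$ with $|z'-m|\le R'/2$, and obtain
$$\int\eta(R,z)u_{R_1}(z-m)u_{R_2}(z-n)\,dz\ls2^{l_1+l_2}\int\eta(R',z')\chi_{R'}(z'-m)\chi_{R'}(z'-n)\,dz'.$$
Here we used $5\gamma\le1$ and $L^{5\gamma}\le2$. Now multiply by $\Gamma_{m,n}\ge0$, sum over $m,n$, and integrate against $dR/R=dR'/R'$. The resulting series in $l_1,l_2$ converges.
\end{proof}

\begin{lemma}\label{ZG}
We have $Z\ls_{L,K}\cG$.
\end{lemma}

\begin{proof}
By \eqref{s}, there is $C_2\ge1$ such that $s(R,z)/s(R,m)\in[C_2^{-1},C_2]$ whenever $|z-m|\le LR$. Suppose that $1<s(R,z)\le4C_2^2$. Then $\eta\gs1$ and $(LR)^2\bar\mu\ls L^2K$. Lemma \ref{GN} at the scale $LR$, Lemma \ref{absorb} and \eqref{E} give
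$$\frac1{LR}\sum_{|m-z|\le LR}a_m^2d_m\ls L^2K\,\bar\mu\,\bar\cD(\bar c)\ls_{L,K}\bar\cE.$$
For each $m$, the set of $R$ with $2C_2\le s(R,m)\le4C_2$ has measure $\gs1$ with respect to $dR/R$, by \eqref{s}. For these $R$, the bound above applies to every $z$ with $|z-m|\le LR$. We integrate in $z$ and $R$, and apply Lemma \ref{compare}.
\end{proof}

\subsection{The interaction functional}
In this subsection, subscripts $0$ and $1$ denote smoothing and not degree. For $u\in\{G,\rho,j,P,\Pi,S\}$, put
$$u_0=\chi_R*u,\qquad u_1=(z\chi)_R*u.$$
Then $R\pa_Ru_0=-R\pa_zu_1$. Define
$$q=\rho_0\Pi_0-j_0P_0,\qquad\cJ=R(\rho_0P_1-\rho_1P_0),\qquad\cF=R(j_0P_1-\rho_1\Pi_0).$$
From $\pa_t\rho+\pa_xj=0$ and $\pa_tP+\pa_x\Pi=S$, direct differentiation gives
\begin{equation}\label{identities}
\frac d{dt}\int G_0P_0\,dz=\int(q+G_0S_0)\,dz,\qquad\pa_t\cJ+\pa_z\cF=R\pa_Rq+R(\rho_0S_1-\rho_1S_0).
\end{equation}
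Our functional is
$$\boxed{\quad I=\int G_0P_0\,dz\Big|_{R=R_0}+\iint(1-H)\,\cJ\,\frac{dz\,dR}R.\quad}$$

We have $|\rho_0|+|\rho_1|+|P_0|+|P_1|\ls\mu_\omega$, and also $s\gs R^2\mu_\omega/(KL)$ and $R\mu_\omega\ls M$. Therefore
$$(1-H)R\mu_\omega\le s^{-\gamma}R\mu_\omega\ls(KL)^\gamma R^{-\gamma}M^{1-\gamma}.$$
The integral of the right-hand side against $dR/R$ over $R\ge R_0$ is $O_{L,K,\gamma}(M)$. Since $\int\mu_\omega\,dz\ls M$, it follows that
\begin{equation}\label{Ibound}
|I|\ls_{L,K,\gamma}M^2.
\end{equation}
For the same reason, the terms containing $S$ contribute $O_{L,K,\gamma}(M\|S\|_{L^1})$ to $dI/dt$.

We now insert \eqref{identities} and integrate by parts in $z$ and in $R$. The boundary term at $R_0$ cancels the term $\int q\,dz$ from the first part of $I$. There is no boundary term at infinity, since $\int|q|\,dz\ls M^2/R$. The function $H$ is Lipschitz in $t$, $z$ and $\log R$, so these steps are justified by first truncating the integral in $R$. We obtain
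\begin{equation}\label{dI}
\frac{dI}{dt}=\iint\Big\{(R\pa_RH)\,q-(\pa_tH)\cJ-(\pa_zH)\cF\Big\}\frac{dz\,dR}R+O_{L,K,\gamma}(M\|S\|_{L^1}).
\end{equation}
The integrand is supported where $s\geq1$.

\emph{The main term.} For every $c$, we have
$$q=\rho_0\,\chi_R*\Lambda_c-(j_0-c\rho_0)(P_0-c\rho_0).$$
Take $c=(j_0+P_0)/(2\rho_0)$. Then the last product equals $-\frac14(j_0-P_0)^2\le0$. Moreover, $\rho_0=(1+O(M))\mu_\chi$ and $|j_0|,|P_0|\le(1+O(M))\mu_\chi$, so that $|c|\le1+\delta_0$. Proposition \ref{pressure}, together with \eqref{variance}, \eqref{Rc}, \eqref{E} and Lemma \ref{absorb}, gives a constant $c_1>0$ such that
\begin{equation}\label{mainterm}
(R\pa_RH)\,q\ge\gamma\eta\Big\{c_1\cE_\chi(R,z)-CL^2K^{-1}\bar\cE\Big\}.
\end{equation}

\emph{The error terms.} Now let $c=c_\omega$, $\mu=\mu_\omega$ and $\cD=\cD_\omega(c)$, all at the scale $R$. We write
$$(\pa_tH)\cJ+(\pa_zH)\cF=(\pa_tH+c\,\pa_zH)\cJ+(\pa_zH)(\cF-c\cJ),$$
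where
\begin{align*}
\cJ&=R\big\{\rho_0(P_1-c\rho_1)-\rho_1(P_0-c\rho_0)\big\},\\
\cF-c\cJ&=R\big\{(j_0-c\rho_0)(P_1-c\rho_1)-\rho_1\,\chi_R*\Lambda_c\big\}.
\end{align*}
Lemma \ref{crude} and Proposition \ref{pressure} give
$$|\cJ|\ls R\mu(\mu\cD)^{1/2},\qquad|\cF-c\cJ|\ls R\mu\cD.$$
By \eqref{s}, we have $|\pa_zH|\ls\gamma\eta/(LR)$. By \eqref{mass} and Lemma \ref{crude} at the scale $LR$,
$$|\pa_tH+c\,\pa_zH|=\frac{\gamma\eta}{LR}\,\frac{|(\omega')_{LR}*(j-c\rho)|}{\omega_{LR}*\rho}\ls\frac{\gamma\eta}{LR}\Big(\frac{\bar\cD(c)}{\bar\mu}\Big)^{1/2}.$$
Since $\mu\ls L\bar\mu$, we deduce that
\begin{equation}\label{err}
|(\pa_tH)\cJ+(\pa_zH)\cF|\ls\gamma\eta L^{-1/2}\big\{\mu\cD+\mu\bar\cD(c)\big\}.
\end{equation}

By \eqref{E} and Lemma \ref{absorb},
$$\mu\cD\ls\cE(R,R;z)+L^2K^{-1}\bar\cE.$$
For the second term in \eqref{err}, write $\cN_{m,n}=v_mg_n-g_mv_n$ with $g=g_c$. Our choice of $c$ gives $[vg]_\omega=0$ at the scale $R$. So the cross term drops out when we expand $\cN_{m,n}^2$, and
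$$\mu\,\overline{[g_c^2+d]}\le\cE(R,LR;z).$$
Using \eqref{Rc} at the scale $LR$, the bound $\mu\ls L\bar\mu$, and Lemma \ref{absorb}, we find that
$$\mu\bar\cD(c)\ls\cE(R,LR;z)+L^3K^{-1}\bar\cE.$$

\emph{Conclusion.} We insert these bounds and \eqref{mainterm} into \eqref{dI}, and apply Lemma \ref{compare}. The result is
$$\frac{dI}{dt}\ge\gamma\Big\{c_1-CL^{-1/2}-CL^3K^{-1}\Big\}\cG-C_{L,K,\gamma}M\|S\|_{L^1}.$$
Choose $L$ large, then $\gamma\in(0,\frac15]$ with $L^{5\gamma}\le2$, and then $K$ large, so that the expression in braces is at least $c_1/2$. These choices depend only on $V$. We integrate over $[0,T]$ and use \eqref{Ibound}, Lemma \ref{ZG} and Proposition \ref{laws} $(i)$:
$$\int_0^TZ\,dt\ls\int_0^T\cG\,dt\ls M^2+M\int_0^T(B+Z)\,dt.$$
This proves Proposition \ref{morawetz}, and completes the proof of Theorem \ref{main}.\qed

\end{document}
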